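\documentclass[reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem*{HalfLine}{Szeg\H{o} theorem on the half-line}
\newtheorem*{Tataru}{Tataru theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\widetilde{\mathcal{K}}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Szeg\H{o} theorem on manifolds]{A spectral Szeg\H{o} theorem on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P25, 58J50, 35L05, 42C05, 60G25}
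\keywords{Szeg\H{o} class, Wave equation, Entropy, Sum rule, Wave operators, Muckenhoupt class}

\begin{abstract}
We find all complete weighted Riemannian manifolds on which the wave equation has finite entropy in the sense of Szeg\H{o}, Krein, and Wiener. They are the manifolds that admit a flow to infinity with finite first-order action. An exact sum rule expresses the entropy through the minimal action, and every flow of finite action carries travelling waves. Consequences include scattering for acoustic media in $\R^n$ with summable local Muckenhoupt characteristics, and a rigidity theorem for periodic media.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}
A positive function $h$ on $\R_+$ with $h,1/h\in L^1_{\rm loc}$ describes a layered medium. Sound in this medium obeys the equation $hp_{tt}=(hp_x)_x$, which is equivalent to the canonical system with Hamiltonian $\operatorname{diag}(h,1/h)$. Let $\mu=w\,dk+\mu_s$ be the spectral measure of that system. In the next statement, the equivalence of $(a)$ and $(b)$ is due to Krein \cite{Kr} and Wiener \cite{Wi}. Condition $(c)$ was found by Bessonov and Denisov \cite{BD1}, who treated all diagonal Hamiltonians.

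\begin{HalfLine}
Each of the conditions below implies the other two:
\begin{itemize}
\item[$(a)$] Fourier transforms of functions from $C_c^\infty(0,\infty)$ are not dense in $L^2(\mu)$;
\item[$(b)$] $\int_\R\frac{\log w(k)}{1+k^2}\,dk>-\infty$;
\item[$(c)$] $\sum_{l\ge0}\bigl(\int_l^{l+2}h\,dx\cdot\int_l^{l+2}h^{-1}dx-4\bigr)<\infty$.
\end{itemize}
\end{HalfLine}

Here $(a)$ is a statement about prediction, $(b)$ is about the spectrum, and $(c)$ is about the medium. Bessonov and Denisov later added a dynamical condition \cite{BD3}: a positive part of a wave stays near its front forever.

\medskip

In this paper we prove such a theorem in all dimensions, with no assumptions on curvature, on topology, or on the behavior of the medium at infinity. The Muckenhoupt sum in $(c)$ is replaced by the action of a flow.

\medskip

Let $M$ be a smooth, connected, complete, noncompact Riemannian manifold of dimension $n\ge1$ without boundary. By a weight we mean a measurable function $h>0$ with $h,1/h\in L^\infty_{\rm loc}(M)$. Put $dm=h\,d\mathrm{vol}$ and $\dv_hV=h^{-1}\dv(hV)$. Let $L=-\dv_h\nabla$ be the self-adjoint operator in $L^2=L^2(M,m)$ given by the form $\int|\nabla f|^2dm$. A \emph{wave} is a solution of $p_{tt}+Lp=0$ of the form
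\begin{equation}\label{wave}
p(t)=\cos(t\sqrt L)f_1+\sin(t\sqrt L)f_2,\qquad f_1,f_2\in L^2.
\end{equation}
Waves will be observed in an open geodesic ball $U\subset M$, which can be arbitrarily small. We write $d(x)=\dist(x,U)$.

\medskip

A \emph{source} is a function $F\in C_c^\infty((0,\infty);L^2(U))$. It is \emph{normalized} if $\int_0^\infty e^{-t}F(t)\,dt=\chi_U$. Define finite even measures $\mu$ and $\mu_F$ on $\R$ by
\begin{align*}
\int_\R e^{ikt}d\mu(k)&=\langle\cos(t\sqrt L)\chi_U,\chi_U\rangle,\\
\int_\R e^{ikt}d\mu_F(k)&=\iint\langle\cos((t+\tau-\tau')\sqrt L)F(\tau),F(\tau')\rangle\,d\tau\,d\tau'.
\end{align*}
Thus $\mu_F$ is the spectrum of the sound radiated by $F$. The measure $\mu$ corresponds to an instantaneous pulse, and the map $k\mapsto k^2$ takes it to the spectral measure of $\chi_U$ for $L$. The entropy of a finite measure $\nu=w\,dk+\nu_s$ is
$$
\J(\nu)=\frac1\pi\int_\R\frac{\log(4\pi w(k))}{1+k^2}\,dk\in[-\infty,\infty).
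$$

A \emph{flow} is a pair $(a,j)$ with the following properties. The amplitude $a>0$ belongs to $H^1_{\rm loc}(M)$, and $a,1/a\in L^\infty_{\rm loc}(M)$. The current $j$ is a vector field in $L^2_{\rm loc}$. Its weak divergence $\rho=\dv_hj$ is a bounded nonnegative function which vanishes outside $U$ and satisfies $\int\rho\,dm=1$. The \emph{action} of a flow is
\begin{equation}\label{action}
\A(a,j)=\int_M\Bigl(|\nabla a|^2+\Bigl|\frac ja-a\nabla d\Bigr|^2\Bigr)dm+\int_U\Bigl(a^2+2\rho\log\frac\rho a\Bigr)dm.
\end{equation}
The integral over $U$ is always finite. So the action is finite when the amplitude varies slowly and the relation $j=a^2\nabla d$ of geometric optics holds up to a square summable error. The main theorem of the paper reads as follows.

\begin{Thm}\label{t1}
Let $h$ be a smooth weight. Then the five conditions below are equivalent, and they do not depend on the choice of $U$:
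\begin{itemize}
\item[$(a)$] some nonzero wave vanishes on $(0,\infty)\times U$;
\item[$(b)$] the entropies $\J(\mu_F)$ of normalized sources are bounded from below;
\item[$(c)$] there is a flow of finite action;
\item[$(d)$] the equation $Lg+g=0$ has a nonzero solution with $\int_{d<R}g^2dm=O(e^{2R})$ as $R\to\infty$;
\item[$(e)$] $\limsup_{t\to\infty}\int_{d>t-\ell}|\cos(t\sqrt L)\chi_U|^2dm>0$ for some $\ell>0$.
\end{itemize}
If they hold, the action attains its minimum and
\begin{equation}\label{sumrule}
\inf_F\J(\mu_F)=1-\min_{(a,j)}\A(a,j),
\end{equation}
where $F$ runs over the normalized sources.
\end{Thm}

Condition $(a)$ is the Krein--Wiener condition. Indeed, consider the stationary Gaussian field on $M$ with covariance operator $\cos((t-t')\sqrt L)$. By duality, $(a)$ says that its values in $U$ during a half-line of times do not determine the field. On the half-line one observes a scalar function, so all normalized sources are filters of a single pulse and $(b)$ is a condition on one measure. In general the whole family enters $(b)$. We make no claim that $\J(\mu)>-\infty$ alone implies $(a)$--$(e)$.

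Smoothness of $h$ is used only for unique continuation. The consequences of $(c)$ hold for all weights, and they include the asymptotics of waves.

\begin{Thm}\label{t2}
Let $h$ be any weight and let $(a,j)$ be a flow of finite action. Then
$$
\J(\mu)\ge1-\A(a,j).
$$
In particular, the absolutely continuous spectrum of $L$ is $[0,\infty)$. For every $\Phi\in C_c(\R)$ there is a wave $p$ such that $\|p(t)-\Phi(d-t)\,a\|_{L^2}\to0$ as $t\to+\infty$.
\end{Thm}

Now let $M$ be the Euclidean space $\R^n$ and let $U$ be its unit ball. Put $Q_z=z+[-1,1]^n$ for $z\in\Z^n$. Given a nonempty open set $\Omega\subset S^{n-1}$, define
$$
\K_\Omega(h)=\sum_z\frac{\langle h\rangle_{Q_z}\langle h^{-1}\rangle_{Q_z}-1}{(1+|z|)^{n-1}}.
$$
The sum is over the cubes $Q_z$ that meet the cone over $\Omega$, and $\langle\cdot\rangle_Q$ is the Lebesgue average over $Q$.

\begin{Thm}\label{t3}
If $\K_\Omega(h)<\infty$, then there is a flow of finite action, and for every $\Phi\in L^2(\R\times\Omega)$, extended by zero to $\R\times S^{n-1}$, there is a wave $p$ such that
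\begin{equation}\label{scat}
\lim_{t\to+\infty}\int_{\R^n}\Bigl|\sqrt{h(x)}\,p(t,x)-|x|^{\frac{1-n}2}\Phi\Bigl(|x|-t,\frac x{|x|}\Bigr)\Bigr|^2dx=0.
\end{equation}
We also have $\J(\mu)\ge\log m(U)-c_n(1+\K_{S^{n-1}}(h))$, where $c_n$ depends only on $n$. For $n=1$, a flow of finite action exists if and only if $\K_\Omega(h)<\infty$ for $\Omega=\{1\}$ or for $\Omega=\{-1\}$.
\end{Thm}

The last assertion identifies condition $(c)$ of Theorem \ref{t1} in dimension one with the Bessonov--Denisov condition. Free waves in $\R^n$ have the asymptotic form shown in \eqref{scat}, so for $\Omega=S^{n-1}$ this relation is the existence of the wave operator. The weight may be discontinuous and unbounded, and it need not have a limit at infinity. Completeness of the wave operator is not addressed here.

Two further results use Theorem \ref{t1} in the direction of necessity. On every manifold, conditions $(a)$--$(e)$ are stable under square summable changes of the weight. In a periodic medium they hold only if the medium is homogeneous. Precise statements are given in Section \ref{s6}.

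\medskip

\noindent{\bf Historical remarks.} The one-dimensional theory is developed in \cite{DM}, \cite{BD1}, \cite{BD2}, \cite{BD3}. It also covers Hamiltonians with vanishing determinant, which have no counterpart in our setting. In higher dimensions, the earlier results known to us are sufficient conditions for decaying perturbations of the free operator. Logarithmic integrals were estimated by Laptev, Naboko, and Safronov \cite{LNS}, \cite{Sa}, and by Denisov \cite{D1}. Denisov's method bounds the entropy from below by the amplitude of the Green function at infinity. Denisov and Kupin \cite{DK} estimated this amplitude through a diffusion with drift. In \cite{D2}, Denisov used it to construct wave operators for the wave equation in $\R^3$ with an oscillating slowly decaying potential. The number $\beta$ of Section \ref{s2} is the squared norm of the same amplitude, and the idea of relating it to entropy belongs to those papers. We show that $\beta$ gives the exact value of two extremal problems, one spectral and one geometric.

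Several other ideas are borrowed. Waves as in $(a)$ form an outgoing subspace in the sense of Lax and Phillips \cite{LP}. The use of Tataru's theorem \cite{Ta} in duality with sources is the basis of Belishev's boundary control method \cite{Be}, \cite{KKL}. Condition $(c)$ resembles the flow criterion for transience of T.~Lyons \cite{Ly}. Functionals similar to \eqref{action} give the exponential decay rate of the Green function in periodic and ergodic media, see Schroeder \cite{Sc} and Rue\ss{} \cite{Ru}. Our minimizer is a product of two solutions, as in Schr\"odinger's bridge problem. The estimates rely on Agmon's weighted identities \cite{Ag} and on logarithmic test functions of Moser's type.

\medskip

\noindent{\bf The structure of the paper.} Section \ref{s2} is devoted to the solutions that appear in condition $(d)$. In Section \ref{s3} we compute the minimal action and attach such a solution to every flow of finite action. Theorems \ref{t1} and \ref{t2} are proved in Section \ref{s4}, and Theorem \ref{t3} in Section \ref{s5}. Section \ref{s6} treats stability and periodic media. Two known lemmas are proved in the Appendix.

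\medskip

\noindent{\bf Notation.} Functions are real-valued. An integral without a domain is taken over $M$, and an integral without a measure is taken against $m$. The space $H^1$ consists of $f\in L^2$ with $\nabla f\in L^2$. Its compactly supported elements form the subspace $H^1_c$, which is dense because $M$ is complete. Note that $|\nabla d|=1-\chi_U$ almost everywhere. For $R>0$ we put
$$
B_R=\{d<R\},\qquad\Sigma_R=B_{R+1}\setminus B_R,\qquad\theta_R=\min(1,(R+1-d)_+),
$$
so that $\nabla\theta_R=-\chi_{\Sigma_R}\nabla d$. We write $[f,\eta]_R=\int_{\Sigma_R}f\eta$ and $[f]_R=(\int_{\Sigma_R}|f|^2)^{1/2}$. In Section \ref{s5}, the symbol $\lesssim$ hides a constant that does not depend on $h$.

\section{Solutions of minimal growth}\label{s2}
In this section and the next one, $h$ is an arbitrary weight. Solutions are weak solutions in $H^1_{\rm loc}$. If $\psi$ is bounded, solutions of $Lf+f=\psi$ are continuous. If also $\psi\ge0$, a nonnegative solution is either zero or strictly positive. See Chapter 8 of \cite{GT}.

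Consider the symmetric and the antisymmetric forms
$$
D(f,\eta)=\int\nabla f\cdot\nabla\eta+\int_Uf\eta,\qquad T(f,\eta)=\int\nabla d\cdot(\eta\nabla f-f\nabla\eta),
$$
and set $D(f)=D(f,f)$. By the Poincar\'e inequality, a family of functions with bounded $D(f)$ is bounded in $H^1_{\rm loc}$. For $f\in H^1_{\rm loc}$ and $\eta\in H^1_c$ we have
$$
D(f,\eta)\pm T(f,\eta)=\int\bigl(\nabla(e^{\mp d}f)\cdot\nabla(e^{\pm d}\eta)+f\eta\bigr).
$$
Given $\psi$ with $|\psi|\le\chi_U$, put $u_\psi=(L+1)^{-1}\psi$ and $v_\psi=e^du_\psi$. For $\psi=\chi_U$ we write simply $u$ and $v$. Then $v>0$, $|v_\psi|\le v$, and
\begin{equation}\label{veq}
D(v_\psi,\eta)+T(v_\psi,\eta)=\int\psi\eta,\qquad\eta\in H^1_c.
\end{equation}
In the same way, $g=e^dy$ solves $Lg+g=0$ if and only if
\begin{equation}\label{yeq}
D(y,\eta)-T(y,\eta)=0,\qquad\eta\in H^1_c.
\end{equation}
Let $\Tt$ be the class of $f\in H^1_{\rm loc}$ such that $\nabla f\in L^2$ and $\sup_R[f]_R<\infty$. For $f,\eta\in\Tt$ we have
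\begin{equation}\label{cut}
\lim_{R\to\infty}D(f,\theta_R\eta)=D(f,\eta),\qquad T(f,\theta_R\eta)+T(\eta,\theta_Rf)=2[f,\eta]_R.
\end{equation}
The first relation holds because $[\eta]_R[\nabla f]_R\to0$. The second one follows from the definition of $T$.

\begin{Lem}\label{l1}
We have $v_\psi\in\Tt$, and the limit $\beta=\lim_{R\to\infty}[v]_R^2$ exists.
\end{Lem}
\begin{proof}
Let $d_R=\min(d,R)$. Testing the equation for $u_\psi$ with $e^{2d_R}u_\psi\in H^1$ gives
$$
\int|\nabla(e^{d_R}u_\psi)|^2+\int(1-|\nabla d_R|^2)e^{2d_R}u_\psi^2=\int\psi u_\psi.
$$
The left side is at least $\int_{B_R}|\nabla v_\psi|^2+e^{-2}[v_\psi]_R^2$, so $v_\psi\in\Tt$. Now \eqref{veq} with $\eta=\theta_Rv$ and \eqref{cut} show that $[v]_R^2\to\int_Uv-D(v)$.
\end{proof}

Denote by $\N$ the space of solutions of $Lg+g=0$ with $\int_{B_R}g^2=O(e^{2R})$. It does not depend on $U$.

\begin{Lem}\label{l2}
Let $Lg+g=0$ and $y=e^{-d}g$. Then for every $t>0$
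\begin{equation}\label{energy}
e^{-2t}\int_{B_t}(g^2+|\nabla g|^2)=\int_{B_t}|\nabla y|^2+\int_Uy^2.
\end{equation}
We have $g\in\N$ if and only if $D(y)<\infty$. In that case $y\in\Tt$, and with $\|g\|_\N^2=D(y)$ we have
\begin{equation}\label{green}
\lim_{R\to\infty}[y]_R=\|g\|_\N,\qquad\int_Ug=2\lim_{R\to\infty}[v,y]_R,\qquad\int_U|g|\le2\sqrt\beta\,\|g\|_\N.
\end{equation}
\end{Lem}
\begin{proof}
Test the equation with $(e^{-2d}-e^{-2t})_+g$. We find that the left side of \eqref{energy} equals
$$
\int_{B_t}e^{-2d}(g^2+|\nabla g|^2-2g\nabla g\cdot\nabla d)=\int_{B_t}\bigl(|\nabla y|^2+(1-|\nabla d|^2)y^2\bigr).
$$
This proves \eqref{energy}. If $D(y)<\infty$, then \eqref{energy} gives $g\in\N$ and $y\in\Tt$. The converse follows from \eqref{energy} and the Caccioppoli inequality $\int_{B_t}|\nabla g|^2\le4\int_{B_{t+1}}g^2$.

The first relation in \eqref{green} follows from \eqref{yeq} with $\eta=\theta_Ry$. Next, take $\eta=\theta_Ry$ in \eqref{veq} and $\eta=\theta_Rv_\psi$ in \eqref{yeq}, and subtract. By \eqref{cut}, we get $\int\psi g=2\lim[v_\psi,y]_R$. The choices $\psi=\chi_U$ and $\psi=\chi_U\operatorname{sgn}g$ give the other two relations.
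\end{proof}

\begin{Lem}\label{l3}
There is a nonnegative $g_0\in\N$ such that $[e^{-d}g_0-v]_R\to0$ as $R\to\infty$. Consequently, $\|g_0\|_\N^2=\beta$ and $\int_Ug_0=2\beta$.
\end{Lem}
\begin{proof}
Let $\eps>0$. The form $T$ is bounded and antisymmetric on $H^1$. By the Lax--Milgram theorem, there is $z_\eps\in H^1$ such that
\begin{equation}\label{zeq}
D(z_\eps,\eta)-T(z_\eps,\eta)+\eps\int z_\eps\eta=\int_U\eta-2D(v,\eta),\qquad\eta\in H^1.
\end{equation}
The right side is at most $CD(\eta)^{1/2}$, so $D(z_\eps)+\eps\int z_\eps^2\le C^2$. By \eqref{veq}, the function $y_\eps=v+z_\eps$ satisfies
\begin{equation}\label{yeps}
D(y_\eps,\eta)-T(y_\eps,\eta)+\eps\int z_\eps\eta=0,\qquad\eta\in H^1_c.
\end{equation}
Let $f=\max(-y_\eps,0)$. Then $f\le|z_\eps|$, so $f\in H^1$, and $z_\eps f\le0$. Taking $\eta=\theta_Rf$ in \eqref{yeps} and letting $R\to\infty$, we get $D(f)=\eps\int z_\eps f\le0$. Hence $y_\eps\ge0$.

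Now take $\eta=(1-\theta_R)z_\eps$ in \eqref{zeq}. This function vanishes on $U$, and $-T(z_\eps,\eta)=[z_\eps]_R^2$. Since $|\nabla z_\eps|^2+2\nabla v\cdot\nabla z_\eps\ge-|\nabla v|^2$, we obtain
\begin{equation}\label{zshell}
[z_\eps]_R^2\le\int_{d>R}|\nabla v|^2-\int_{\Sigma_R}z_\eps\nabla(z_\eps+2v)\cdot\nabla d.
\end{equation}
Along some sequence $\eps\to0$, the functions $z_\eps$ converge weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to a function $z$ with $D(z)<\infty$. Inequality \eqref{zshell} passes to the limit and yields
$$
[z]_R^2\le2\int_{d>R}|\nabla v|^2+[\nabla(z+2v)]_R^2\to0,\qquad R\to\infty.
$$
By \eqref{yeps}, the nonnegative function $y=v+z$ solves \eqref{yeq}. Put $g_0=e^dy$ and apply Lemma \ref{l2}.
\end{proof}

\section{Some estimates of the action}\label{s3}
For a flow $(a,j)$ we use the notation
$$
Z=\frac ja-a\nabla d,\qquad\Lag=|\nabla a|^2+|Z|^2,\qquad\text{so that}\quad j=a^2\nabla d+aZ.
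$$
Testing $\dv_hj=\rho$ with $\theta_R$ gives $\int_{\Sigma_R}(a^2+aZ\cdot\nabla d)=1$. If the action is finite, then $[Z]_R\to0$, and therefore
\begin{equation}\label{aone}
\lim_{R\to\infty}[a]_R=1.
\end{equation}

The next lemma compares $a$ with a nonnegative function $f\in H^1_{\rm loc}$. For $\eps>0$ put
\begin{equation}\label{defs}
\sigma=\log\Bigl(\frac fa+\eps\Bigr),\qquad\eta=ae^{-\sigma},\qquad q=1-\eps e^{-\sigma},\qquad\Psi=2\sigma-q.
\end{equation}
These functions belong to $H^1_{\rm loc}$, and
\begin{equation}\label{bounds}
0\le q\le1,\qquad\eta\le a/\eps,\qquad a|\sigma|+a|\Psi|\le C_\eps(a+f).
\end{equation}

\begin{Lem}\label{l4}
For every nonnegative Lipschitz function $\theta$ with compact support,
\begin{multline}\label{key}
D(f,\theta\eta)\pm T(f,\theta\eta)\le\int\theta\Lag+\int_U\theta a^2+\int\eta\nabla f\cdot\nabla\theta\\
\mp\int\theta\rho\Psi\mp\int(2\sigma a^2\nabla d+\Psi aZ)\cdot\nabla\theta.
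\end{multline}
\end{Lem}
\begin{proof}
Let $\zeta=a\nabla\sigma$. From \eqref{defs} we get
\begin{equation}\label{grads}
\nabla f=e^\sigma(q\nabla a+\zeta),\qquad\nabla\eta=e^{-\sigma}(\nabla a-\zeta),\qquad f\eta=qa^2,
\end{equation}
and hence $\eta\nabla f-f\nabla\eta=a(1+q)\zeta=a^2\nabla\Psi$. Thus,
$$
T(f,\theta\eta)=\int\theta a^2\nabla d\cdot\nabla\Psi-\int qa^2\nabla d\cdot\nabla\theta.
$$
In the first integral, substitute $a^2\nabla d=j-aZ$ and use $\int j\cdot\nabla(\theta\Psi)=-\int\theta\rho\Psi$. Since $\Psi+q=2\sigma$, the result is
$$
T(f,\theta\eta)=-\int\theta(1+q)Z\cdot\zeta-\int\theta\rho\Psi-\int(2\sigma a^2\nabla d+\Psi aZ)\cdot\nabla\theta.
$$
Also, $D(f,\theta\eta)=\int\theta\nabla f\cdot\nabla\eta+\int_U\theta qa^2+\int\eta\nabla f\cdot\nabla\theta$. It remains to use \eqref{grads}, complete the square, and apply convexity:
\begin{align*}
\nabla f\cdot\nabla\eta\mp(1+q)Z\cdot\zeta&=q|\nabla a|^2+\bigl((1-q)\nabla a\mp(1+q)Z\bigr)\cdot\zeta-|\zeta|^2\\
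&\le q|\nabla a|^2+\Bigl|\frac{1-q}2\nabla a\mp\frac{1+q}2Z\Bigr|^2\le\frac{1+q}2\Lag\le\Lag.\qedhere
\end{align*}
\end{proof}

\subsection{A lower bound for the action}
\begin{Prop}\label{p1}
If $(a,j)$ is a flow of finite action, then $\beta>0$ and $\A(a,j)\ge1-\log(4\beta)$.
\end{Prop}
\begin{proof}
Use \eqref{key} with the upper sign, $f=v$, and $\theta=\theta_R$. By \eqref{veq}, its left side equals $\int_U\eta$. The terms containing $\eta\nabla v$ and $\Psi aZ$ tend to zero as $R\to\infty$, by \eqref{bounds}, \eqref{aone}, and Lemma \ref{l1}. Therefore,
\begin{equation}\label{low}
\int_U(\eta+\rho\Psi)\le\int\Lag+\int_Ua^2+\limsup_{R\to\infty}\int_{\Sigma_R}2\sigma a^2.
\end{equation}
Jensen's inequality gives
$$
\int_{\Sigma_R}2\sigma a^2\le[a]_R^2\log\frac{[v+\eps a]_R^2}{[a]_R^2},
$$
so the upper limit in \eqref{low} is at most $2\log(\sqrt\beta+\eps)$. Minimizing over $\sigma$ pointwise, we also have
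$$
\eta+\rho\Psi\ge ae^{-\sigma}+2\rho\sigma-\rho\ge\rho-2\rho\log\frac{2\rho}a.
$$
Since $\int\rho=1$, inequality \eqref{low} now gives $1-\log4\le\A(a,j)+2\log(\sqrt\beta+\eps)$. Let $\eps\to0$.
\end{proof}

\subsection{An upper bound for the action}
\begin{Prop}\label{p2}
Suppose that $\beta>0$, and let $g_0$ be the solution from Lemma \ref{l3}. Then
$$
a=\sqrt{\frac{ug_0}\beta},\qquad j=\frac{u\nabla g_0-g_0\nabla u}{2\beta}
$$
is a flow, and $\A(a,j)=1-\log(4\beta)$.
\end{Prop}
\begin{proof}
The functions $u$ and $g_0$ are continuous and positive. Their equations give $\rho=\dv_hj=\chi_Ug_0/(2\beta)$, and $\int\rho=1$ by Lemma \ref{l3}. So $(a,j)$ is a flow.

Put $y=e^{-d}g_0$ and $s=\log(y/v)$. Then $a^2=vy/\beta$ and $j=a^2(\nabla d+\frac12\nabla s)$. It follows that
$$
Z=\frac a2\nabla s,\qquad|\nabla a|^2-|Z|^2=\frac{\nabla v\cdot\nabla y}\beta,\qquad\frac{\rho^2}{a^2}=\frac{e^s}{4\beta}\quad\text{on }U.
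$$
Hence
\begin{equation}\label{up1}
\A(a,j)=2\int|Z|^2+\frac{D(v,y)}\beta+\int\rho s-\log(4\beta).
\end{equation}
Let $\theta$ be a Lipschitz function with compact support, equal to $1$ on $U$. Test the equation $\dv_hj=\rho$ with $\theta s$, and equation \eqref{veq} with $\theta y$. Since $y\nabla v-v\nabla y=-\beta a^2\nabla s$, we get
\begin{align*}
2\int\theta|Z|^2+\int\theta a^2\nabla d\cdot\nabla s&=-\int\rho s-\int sj\cdot\nabla\theta,\\
\frac{D(v,\theta y)}\beta-\int\theta a^2\nabla d\cdot\nabla s&=2+\int a^2\nabla d\cdot\nabla\theta.
\end{align*}
The sum of these identities is
\begin{equation}\label{up2}
2\int\theta|Z|^2+\frac{D(v,\theta y)}\beta+\int\rho s=2+\int(a^2\nabla d-sa^2\nabla d-saZ)\cdot\nabla\theta.
\end{equation}
The inequality $\sqrt{vy}\,|\log(y/v)|\le|y-v|$ and Lemma \ref{l3} show that $[as]_R\to0$. The same lemma gives $[a]_R\to1$.

First take $\theta=\theta_R^2$ in \eqref{up2}. We get $\|\theta_RZ\|_{L^2}^2\le C+C\|\theta_RZ\|_{L^2}$ with $C$ independent of $R$, so $Z\in L^2$. Now take $\theta=\theta_R$ and let $R\to\infty$. The right side of \eqref{up2} tends to $1$. Comparison with \eqref{up1} finishes the proof.
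\end{proof}

\subsection{The amplitude of a flow}
The next result shows that every flow of finite action describes the asymptotics of an exact solution.

\begin{Prop}\label{p3}
If $(a,j)$ is a flow of finite action, then there is $g\in\N$ such that $[e^{-d}g-a]_R\to0$ as $R\to\infty$.
\end{Prop}
\begin{proof}
For $\delta\in(0,\frac14)$ put $\omega=e^{-\delta d}$. Let $H^1_\omega$ be the Hilbert space with the squared norm $\int\omega(f^2+|\nabla f|^2)$. By \eqref{aone}, $A_\delta=\delta\int\omega a^2\to1$ as $\delta\to0$. We look for $f=f_\delta\in H^1_\omega$ such that
\begin{equation}\label{feq}
D(f,\omega\xi)-T(f,\omega\xi)+2\delta\int\omega f\xi=2\delta\int\omega a\xi,\qquad\xi\in H^1_\omega.
\end{equation}
Set $P=\int\omega|\nabla f|^2+\int_Uf^2$ and $Q=\delta\int\omega f^2$. We have $D(f,\omega f)\ge P-\sqrt{\delta PQ}$ and $T(f,\omega f)\le Q$. So for $\xi=f$ the left side of \eqref{feq} is at least $(1-\sqrt\delta)(P+Q)$, and the Lax--Milgram theorem provides a solution. It is nonnegative, as one sees by taking $\xi=\max(-f,0)$. The choice $\xi=f$ gives $(1-\sqrt\delta)(P+Q)\le2\sqrt{A_\delta Q}$. Hence
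\begin{equation}\label{PQ}
P\le(1-\sqrt\delta)^{-2}A_\delta,\qquad Q\le4(1-\sqrt\delta)^{-2}A_\delta.
\end{equation}
Along some sequence $\delta\to0$, the functions $f_\delta$ converge weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to a solution $y\ge0$ of \eqref{yeq} with $D(y)\le1$. By Lemma \ref{l2}, $g=e^dy\in\N$ and $\lim[y]_R\le1$. Since
$$
[y-a]_R^2=[y]_R^2-[a]_R^2+2[a,a-y]_R,
$$
it is enough to prove that $\limsup_{R\to\infty}[a,a-y]_R\le0$.

Apply \eqref{key} with the lower sign, $f=f_\delta$, $\eps=1$, and $\theta=(1-\theta_R)\omega$. This $\theta$ is admissible: replace it by $\theta\theta_N$, let $N\to\infty$, and use dominated convergence together with \eqref{bounds} and \eqref{grads}. The same relations show that $\eta\in H^1_\omega$. By \eqref{feq}, the left side of \eqref{key} equals $-2\delta\int\theta a^2\frac{f-a}{f+a}$. The function $\theta$ vanishes on $U$, so $\int j\cdot\nabla\theta=0$, and we may subtract $\log4$ from both $2\sigma$ and $\Psi$ in the last integral of \eqref{key}. We obtain
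$$
0\le\int_{d>R}\Lag+2\delta\int\theta a^2\frac{f-a}{f+a}+\int\Bigl(2a^2\log\frac{f+a}{2a}\,\nabla d+W\Bigr)\cdot\nabla\theta,
$$
where $W=\eta\nabla f+(\Psi-\log4)aZ$. Here $\nabla\theta=(\omega\chi_{\Sigma_R}-\delta\theta)\nabla d$ and
$$
\frac{f-a}{f+a}\le\log\frac{f+a}{2a}\le\frac{f-a}{2a}.
$$
Therefore,
\begin{equation}\label{corr}
\int_{\Sigma_R}\omega a(a-f)\le\int_{d>R}\Lag+\int_{\Sigma_R}\omega W\cdot\nabla d+\delta\int\omega|W|.
\end{equation}
We have $|W|\le a|\nabla f|+C(a+f)|Z|$. By \eqref{PQ} and the Cauchy--Schwarz inequality, the last term in \eqref{corr} is $O(\sqrt\delta)$. The quantities $\eta$ and $a\Psi$ are Lipschitz functions of $f$ with absolute constants, so they converge in $L^2_{\rm loc}$ along our sequence. Thus we can let $\delta\to0$ in \eqref{corr} and conclude that
$$
[a,a-y]_R\le\int_{d>R}\Lag+[a]_R[\nabla y]_R+C[a+y]_R[Z]_R.
$$
The right side tends to zero as $R\to\infty$.
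\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{s4}
Let $\Hh$ be the Hilbert space of pairs $X=(f,V)$, where $f$ is a function and $V$ is a vector field, both square summable against $m$. Regard $\nabla$ as a closed operator with domain $H^1$, so that $\dv_h=-\nabla^*$ and $L=\nabla^*\nabla$. The skew-adjoint operator $G(f,V)=(\dv_hV,\nabla f)$ generates a group of isometries $S(t)$ on $\Hh$. Denote the first component of $S(t)X$ by $p_X(t)$. If $\nabla=\mathcal V\sqrt L$ is the polar decomposition, then
$$
p_X(t)=\cos(t\sqrt L)f-\sin(t\sqrt L)\mathcal V^*V.
$$
Hence the functions $p_X$ are exactly the waves \eqref{wave}.

We need three known results. The two lemmas are proved in the Appendix.

\begin{Lem}\label{l5}
The support of $S(t)X$ lies in the closed $|t|$-neighborhood of the support of $X$.
\end{Lem}

\begin{Lem}\label{l6}
Let $\nu$ be a finite even measure on $\R$. Then $e^{\J(\nu)}=\inf\int_\R|\widehat\kappa|^2d\nu$, where $\widehat\kappa(k)=\int_0^\infty\kappa(t)e^{ikt}dt$ and the infimum is over real $\kappa\in C_c^\infty(0,\infty)$ with $\widehat\kappa(i)=1$.
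\end{Lem}

\begin{Tataru}
Let $h$ be smooth. If a smooth solution of $p_{tt}+Lp=0$ vanishes on $(0,2\tau)\times U$, then it vanishes on the set $\{(t,x):d(x)<\tau-|t-\tau|\}$.
\end{Tataru}

This is the global form of the local uniqueness theorem of \cite{Ta}, see \cite{KKL} and \cite{LL}. The next two lemmas identify $\N$ with the waves that decay purely exponentially inside the light cone.

\begin{Lem}\label{l7}
For every weight $h$ and every $g\in\N$, there is $X\in\Hh$ such that $\|X\|\le\|g\|_\N$ and $S(t)X=e^{-t}(g,-\nabla g)$ on $B_t$ for all $t>0$.
\end{Lem}
\begin{proof}
Put $\Gamma(t)=e^{-t}(g,-\nabla g)$ and $X_\tau=S(-\tau)(\chi_{B_\tau}\Gamma(\tau))$. By \eqref{energy}, $\|X_\tau\|\le\|g\|_\N$. The pair $\theta_\tau\Gamma(t)$ belongs to the domain of $G$, and $(\partial_t-G)(\theta_\tau\Gamma)$ vanishes on $B_\tau$. At time $t=\tau$, the difference $S(t)X_\tau-\theta_\tau\Gamma(t)$ vanishes on $B_\tau$. By Duhamel's formula and Lemma \ref{l5}, it vanishes on $B_t$ for $0<t\le\tau$. Let $X$ be a weak limit point of $X_\tau$ as $\tau\to\infty$.
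\end{proof}

\begin{Lem}\label{l8}
Let $h$ be smooth. Suppose that $p_X(t)=e^{-t}f$ on $U$ for all $t>0$, where $f\in L^2(U)$. Then $f$ extends to some $g\in\N$ with $\|g\|_\N\le\|X\|$.
\end{Lem}
\begin{proof}
For $\kappa\in C_c^\infty(0,\infty)$, the wave $p_\kappa(t)=\int\kappa(\tau)p_X(t+\tau)\,d\tau$ is smooth by elliptic regularity. The solution $(\partial_t+1)p_\kappa$ vanishes on $(0,\infty)\times U$. By the Tataru theorem, it vanishes in the cone $\{t>d(x)\}$. Letting $\kappa$ approach the Dirac mass at zero, we get $p_X(t,x)=e^{-t}g(x)$ in the cone for some $g\in L^2_{\rm loc}(M)$. The wave equation gives $Lg+g=0$, so $g$ is smooth.

The second component $V$ of $S(t)X$ satisfies $\partial_tV=\nabla p_X$. Hence $V=-e^{-t}\nabla g+V_0(x)$ in the cone. It follows that $S(t)X$ converges weakly to $X_\infty=(0,V_0)$ as $t\to\infty$. This limit is fixed by the group, so $\langle X,X_\infty\rangle=\langle S(t)X,X_\infty\rangle\to\|X_\infty\|^2$. Therefore $\|X-X_\infty\|\le\|X\|$. Since $S(t)(X-X_\infty)=e^{-t}(g,-\nabla g)$ on $B_t$, the claim follows from \eqref{energy}.
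\end{proof}

\begin{Prop}\label{p4}
For every weight we have $\J(\mu)\ge\inf_F\J(\mu_F)\ge\log(4\beta)$, where $F$ runs over the normalized sources. If $h$ is smooth, then $\inf_F\J(\mu_F)=\log(4\beta)$.
\end{Prop}
\begin{proof}
For a source $F$ put $X_F=\int_0^\infty S(-t)(F(t),0)\,dt$. Then $\langle S(t)X_F,X_F\rangle=\int e^{ikt}d\mu_F$ and
\begin{equation}\label{dual}
\langle X_F,X\rangle=\int_0^\infty\langle F(t),p_X(t)\rangle\,dt,\qquad X\in\Hh.
\end{equation}
Let $\lambda$ be the infimum of $\|X_F\|^2=\mu_F(\R)$ over normalized sources.

By Jensen's inequality and the identity $\frac1\pi\int_\R\frac{\log(1+k^2)}{1+k^2}dk=\log4$, we have $e^{\J(\mu_F)}\le\mu_F(\R)$. On the other hand, let $\kappa$ be as in Lemma \ref{l6}. If $F$ is normalized, then so is $\kappa*F$, and $\mu_{\kappa*F}=|\widehat\kappa|^2\mu_F$. That lemma now gives $\lambda\le e^{\J(\mu_F)}$. The sources $\kappa(t)\chi_U$ give $\lambda\le e^{\J(\mu)}$ in the same way. Thus,
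$$
\J(\mu)\ge\log\lambda=\inf_F\J(\mu_F).
$$

Apply Lemma \ref{l7} to the solution $g_0$ of Lemma \ref{l3}. For normalized $F$, formula \eqref{dual} gives $2\beta=\int_Ug_0=\langle X_F,X\rangle\le\sqrt\beta\,\|X_F\|$. Hence $\lambda\ge4\beta$.

Now assume that $h$ is smooth. Let $X$ be the element of least norm in the closure of the affine space $\{X_F:F\text{ is normalized}\}$. Then $\langle X_F,X\rangle=\|X\|^2=\lambda$ for normalized $F$, and $\langle X_F,X\rangle=0$ whenever $\int_0^\infty e^{-t}F(t)\,dt=0$. By \eqref{dual}, the restriction of $e^tp_X(t)$ to $U$ does not depend on $t>0$. Lemma \ref{l8} extends it to some $g\in\N$ with $\|g\|_\N\le\sqrt\lambda$. From \eqref{dual} and \eqref{green} we get $\lambda=\int_Ug\le2\sqrt{\beta\lambda}$, that is, $\lambda\le4\beta$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t1}.} By Proposition \ref{p4}, condition $(b)$ is equivalent to $\beta>0$. By Propositions \ref{p1} and \ref{p2}, so is $(c)$. These three propositions also give \eqref{sumrule}.

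If $\beta>0$, then $(d)$ holds by Lemma \ref{l3}. If $\beta=0$, then every $g\in\N$ vanishes on $U$ by \eqref{green}, and the Tataru theorem applied to $e^{-t}g$ gives $g=0$. So $(d)$ is equivalent to $\beta>0$ as well. This condition does not involve $U$. It remains to prove the implications $(d)\Rightarrow(e)\Rightarrow(a)\Rightarrow(d)$. Put $X_0=(\chi_U,0)$.

\smallskip

$(d)\Rightarrow(e)$. Let $X$ correspond to $g_0$ by Lemma \ref{l7}, and put $Y=X-eS(1)X$. Then $S(t)Y=0$ on $B_t$ for $t>0$, and $X=-\sum_{\ell\ge1}e^{-\ell}S(-\ell)Y$. Since $\langle X,X_0\rangle=2\beta>0$, there is $\ell\ge1$ for which $Y'=S(-\ell)Y$ is not orthogonal to $X_0$. For $t>\ell$, the function $p_{Y'}(t)$ vanishes on $B_{t-\ell}$, and
$$
2\langle\cos(t\sqrt L)\chi_U,p_{Y'}(t)\rangle=\langle(S(t)+S(-t))X_0,S(t)Y'\rangle=\langle X_0,Y'\rangle\ne0,
$$
because $S(2t)Y'=0$ on $U$. The Cauchy--Schwarz inequality gives $(e)$.

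\smallskip

$(e)\Rightarrow(a)$. Choose $t_l\to\infty$ so that the functions $f_l=\chi_{\{d>t_l-\ell\}}\cos(t_l\sqrt L)\chi_U$ satisfy $\|f_l\|^2\ge c>0$. The vectors $Y_l=S(-t_l)(f_l,0)$ are bounded, and $\langle Y_l,X_0\rangle=\|f_l\|^2$. By Lemma \ref{l5}, $S(t)Y_l=0$ on $U$ for $\ell<t\le t_l$. If $Y$ is a weak limit point of $Y_l$, then $p_Y(0)\ne0$, and the wave $p_Y(\cdot+\ell)$ vanishes on $(0,\infty)\times U$.

\smallskip

$(a)\Rightarrow(d)$. Suppose that $\N=\{0\}$ and that $p_X$ vanishes on $(0,\infty)\times U$. Put $\mathcal R=\int_0^\infty e^{-\tau}S(-\tau)\,d\tau$. For $t\ge0$ we have
$$
p_{\mathcal RX}(t)=e^{-t}\int_0^\infty e^{-\tau}p_X(-\tau)\,d\tau\quad\text{on }U.
$$
By Lemma \ref{l8}, $p_{\mathcal RX}$ vanishes on $[0,\infty)\times U$. Repeating the argument, we get
$$
0=l!\,p_{\mathcal R^{l+1}X}(0)=\int_0^\infty\tau^le^{-\tau}p_X(-\tau)\,d\tau\quad\text{on }U,\qquad l\ge0.
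$$
So the Laplace transform of the bounded function $\tau\mapsto p_X(-\tau)|_U$ has a zero of infinite order at the point $1$. Therefore $p_X=0$ on $\R\times U$, and $p_X=0$ by the Tataru theorem applied to its mollifications in time. Thus $(a)$ fails. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{t2}.} The bound for $\J(\mu)$ follows from Propositions \ref{p1} and \ref{p4}. It shows that the density of $\mu$ is positive almost everywhere, which gives the claim about the spectrum. For the last assertion we prove more: for every $\Phi\in C_c(\R)$ there is $X\in\Hh$ such that
\begin{equation}\label{trav}
\lim_{t\to+\infty}\bigl\|S(t)X-\Phi(d-t)\,a\cdot(1,-\nabla d)\bigr\|=0.
\end{equation}
Take $g=e^dy$ from Proposition \ref{p3} and the corresponding $X$ from Lemma \ref{l7}. By \eqref{energy}, the norm of $\chi_{B_t}S(t)X$ tends to $\|g\|_\N\ge\|X\|$. So the part of $S(t)X$ outside $B_t$ tends to zero. On $B_t$ we have $S(t)X=e^{d-t}(y,-y\nabla d-\nabla y)$. Since $[y-a]_R\to0$ and $[\nabla y]_R\to0$,
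$$
\int_{B_t}e^{2(d-t)}\bigl((y-a)^2+|\nabla y|^2\bigr)\to0.
$$
This proves \eqref{trav} for the profile $\Phi(s)=e^s\chi_{(-\infty,0)}(s)$.

The profiles for which \eqref{trav} can be achieved form a linear space invariant under translations. This space therefore contains $e^s\chi_{[s_1,s_2)}(s)$ for all $s_1<s_2$. Every $\Phi\in C_c(\R)$ is a uniform limit of linear combinations $\Phi_l$ of these functions, all supported in one bounded interval. By \eqref{aone}, $\|(\Phi-\Phi_l)(d-t)a\|_{L^2}\le C\sup|\Phi-\Phi_l|$ with $C$ independent of $t$ and $l$. Hence the corresponding vectors $X_l$ converge, and their limit satisfies \eqref{trav}. \qed

\section{Weights with summable Muckenhoupt characteristic and proof of Theorem \ref{t3}}\label{s5}
Here $M=\R^n$ and $d(x)=(|x|-1)_+$. Put $\varphi(s)=s+1/s-2$ for $s>0$. The function $\varphi(e^\tau)=4\sinh^2(\tau/2)$ is convex in $\tau$, and
\begin{equation}\label{phi}
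\log^2s\le\varphi(s),\qquad(\sqrt s-1)^2\le\varphi(s),\qquad s^{\pm1}\le2+\varphi(s).
\end{equation}
For $z\in\Z^n$ define
$$
A_z=\langle h\rangle_{Q_z}\langle h^{-1}\rangle_{Q_z},\qquad\eps_z=\sqrt{A_z}-1,\qquad h_z=\bigl(\langle h\rangle_{Q_z}/\langle h^{-1}\rangle_{Q_z}\bigr)^{1/2}.
$$
Then $A_z-1=\eps_z(2+\eps_z)$ and
\begin{equation}\label{minc}
2\eps_z=\langle\varphi(h/h_z)\rangle_{Q_z}=\min_{c>0}\langle\varphi(h/c)\rangle_{Q_z}.
\end{equation}
A cell is a unit cube $P$ with vertices in $\Z^n$. Let $\eps_P$ be the maximum of $\eps_z$ over its vertices.

\begin{Lem}\label{l9}
Define $\bar h$ by $\log\bar h(x)=\sum_z\log h_z\cdot\prod_{i=1}^n(1-|x_i-z_i|)_+$. Then on every cell $P$ we have
$$
\int_P\varphi(h/\bar h)\,dx\lesssim\eps_P,\qquad\sup_P|\nabla\log\bar h|^2\lesssim\eps_P.
$$
\end{Lem}
\begin{proof}
If $z$ is a vertex of $P$, then $P\subset Q_z$, so $\int_P\varphi(h/h_z)\,dx\lesssim\eps_P$ by \eqref{minc}. On $P$, the function $\log\bar h$ is a convex combination of the numbers $\log h_z$ over the vertices. Convexity gives the first estimate. By \eqref{phi}, $\int_P|\log h-\log h_z|^2dx\lesssim\eps_P$. Hence $|\log h_z-\log h_{z'}|^2\lesssim\eps_P$ for any two vertices, which gives the second estimate.
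\end{proof}

\noindent{\bf Proof of Theorem \ref{t3}.} Suppose that $\K_\Omega(h)<\infty$. Take a Lipschitz function $\kappa\ge0$ on $S^{n-1}$ with support in $\Omega$ and unit norm in $L^2(S^{n-1})$. Put
$$
j(x)=\frac{\kappa^2(x/|x|)\,x}{h(x)\max(1,|x|)^n}.
$$
Then $\rho=\dv_hj=n\kappa^2\chi_U/h$ and $\int\rho\,dm=1$. Let $\alpha(x)=\kappa(x/|x|)|x|^{(1-n)/2}$ for $|x|\ge1$. Extend $\alpha$ to a nonnegative Lipschitz function on $U$, constant if $\kappa$ is constant, and put $a_0=\alpha/\sqrt{\bar h}$. If $\kappa$ is constant, take $a=a_0$. Otherwise take $a=(a_0^2+u^2)^{1/2}$, where $u=(L+1)^{-1}\chi_U\in H^1$. In both cases $(a,j)$ is a flow.

We estimate the action in the second case. In the first case the terms with $u$ are absent. Outside $U$ we have $hj=\alpha^2\nabla d$, so
$$
h|Z|^2=\frac{\alpha^4}{ha^2}+ha^2-2\alpha^2\le\alpha^2\varphi(h/\bar h)+hu^2.
$$
Also, $|\nabla a|^2\le|\nabla a_0|^2+|\nabla u|^2$, and by \eqref{phi}
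$$
h|\nabla a_0|^2\lesssim\bigl(|\nabla\alpha|^2+\alpha^2|\nabla\log\bar h|^2\bigr)\bigl(2+\varphi(h/\bar h)\bigr).
$$
Note that $\alpha^2\lesssim(1+|x|)^{1-n}$ and $|\nabla\alpha|^2\lesssim(1+|x|)^{-1-n}$. For a cell $P$ with a vertex $z$, Lemma \ref{l9} gives
\begin{equation}\label{cell}
\int_P\bigl(h|\nabla a_0|^2+\alpha^2\varphi(h/\bar h)\bigr)dx\lesssim\frac1{(1+|z|)^{n+1}}+\frac{\eps_P(1+\eps_P)}{(1+|z|)^{n-1}}.
\end{equation}
Outside $U$, the function $\alpha$ vanishes off the cone over $\Omega$. The sum of the right sides of \eqref{cell} over the cells meeting this cone is $\lesssim1+\K_\Omega(h)$. Thus the action is finite.

\smallskip

By \eqref{phi}, $|\sqrt h\,a-\alpha|^2\le2\alpha^2\varphi(h/\bar h)+2hu^2$, which is Lebesgue integrable. Hence $a$ can be replaced by $\alpha/\sqrt h$ in \eqref{trav}. We conclude that for $\Phi(s,\vartheta)=\Phi_1(s)\kappa(\vartheta)$ with $\Phi_1\in C_c(\R)$ there is $X\in\Hh$ such that
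\begin{equation}\label{scat2}
\sqrt h\,S(t)X-|x|^{\frac{1-n}2}\Phi\Bigl(|x|-t,\frac x{|x|}\Bigr)\Bigl(1,-\frac x{|x|}\Bigr)\to0\quad\text{in }L^2(dx).
\end{equation}
Such products span a dense subspace of $L^2(\R\times\Omega)$. The norm of the second term in \eqref{scat2} never exceeds $\sqrt2\|\Phi\|$, so $\|X\|\le\sqrt2\|\Phi\|$ on that subspace. Therefore \eqref{scat2} extends to all $\Phi\in L^2(\R\times\Omega)$. This proves \eqref{scat}.

\smallskip

Next, let $\Omega=S^{n-1}$ and let $\kappa$ be constant. Multiplying $h$ by a constant does not change $\J(\mu)-\log m(U)$, so we may assume that $m(U)=1$. On $U$ we have $h(|Z|^2+a^2)\lesssim2+\varphi(h/\bar h)$, and
$$
\int_U2\rho\log\frac\rho a\,dm=\bigl\langle2\log(\bar h/h)-\log\bar h\bigr\rangle_U+c
$$
with $c$ depending only on $n$. Since $1\le\int_{Q_0}h\,dx=2^nh_0(1+\eps_0)$, we have $-\log h_0\le n+\eps_0$. Lemma \ref{l9} and \eqref{cell} now give $\A(a,j)\lesssim1+\K_\Omega(h)$. The bound for $\J(\mu)$ follows from Theorem \ref{t2}.

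\smallskip

Finally, let $n=1$ and let $(a,j)$ be a flow of finite action. The function $hj$ is constant on each of the half-lines $\pm x>1$, and the two outward fluxes add up to $1$. By symmetry we may assume that $hj=c>0$ for $x>1$. With $b=a^2h/c$ we have there
$$
h\Lag=c\bigl(b\,|(\log a)'|^2+\varphi(b)\bigr).
$$
Let $\delta_z$ be the integral of $h\Lag/c$ over $Q_z$ with respect to $dx$, so that $\sum_{z\ge2}\delta_z<\infty$. If $\delta_z\le1$, then $\int_{Q_z}b^{-1}dx\le5$, and the oscillation of $\log a$ on $Q_z$ is at most $\sqrt{5\delta_z}$. Hence $h\,a(z)^2/c=be^\tau$ on $Q_z$, where $\tau^2\le20\delta_z$. For bounded $\tau$, the addition formula for $\sinh$ gives $\varphi(be^\tau)\lesssim\varphi(b)+\tau^2$. By \eqref{minc}, $\eps_z\lesssim\delta_z$ for large $z$. Thus $\K_{\{1\}}(h)<\infty$. \qed

\section{Stability and periodic media}\label{s6}
Let us say that a manifold with a smooth weight belongs to the \emph{Szeg\H{o} class} if it satisfies the conditions of Theorem \ref{t1}. Our first application shows that this class is stable under square summable perturbations, whatever the background is.

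\begin{Prop}\label{p5}
Let $h$ and $\tilde h$ be smooth weights on $M$. Denote by $\omega_l$ the oscillation of $\log(\tilde h/h)$ on the set $\{l\le d\le l+1\}$. If $\sum_{l\ge1}\omega_l^2<\infty$ and $(M,h)$ belongs to the Szeg\H{o} class, then so does $(M,\tilde h)$.
\end{Prop}
\begin{proof}
For each $l\ge1$, let $s(l)$ be one of the values of $\log(\tilde h/h)$ on $\{d=l\}$. Interpolate linearly, and let $s$ be constant on $[0,1]$. Then $\tilde h=he^{s(d)+r}$, where $|s'(d)|\le\omega_l$ and $|r|\le\omega_l$ almost everywhere on $\Sigma_l$. Given a flow $(a,j)$ of finite action for $h$, put $\tilde a=ae^{-s(d)/2}$ and $\tilde j=jh/\tilde h$. This is a flow for $\tilde h$, and
$$
\tilde h\Bigl(|\nabla\tilde a|^2+\Bigl|\frac{\tilde j}{\tilde a}-\tilde a\nabla d\Bigr|^2\Bigr)=he^r\Bigl(\bigl|\nabla a-\tfrac12s'(d)a\nabla d\bigr|^2+\bigl|e^{-r}Z+(e^{-r}-1)a\nabla d\bigr|^2\Bigr).
$$
On $\Sigma_l$ the right side is at most $Ch(\Lag+\omega_l^2a^2)$. By \eqref{aone}, the new action is finite.
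\end{proof}

The second application shows that in an inhomogeneous periodic medium no nonzero wave can leave an open set in permanent silence.

\begin{Prop}\label{p6}
Let $n\ge2$, and let $M$ be $\R^n$ with a smooth $\Z^n$-periodic metric and a smooth $\Z^n$-periodic weight. Then $(M,h)$ belongs to the Szeg\H{o} class if and only if the metric is flat and $h$ is constant.
\end{Prop}
\begin{proof}
A flat $M$ is isometric to the Euclidean space, so sufficiency follows from Theorem \ref{t3}. For necessity we use two published results.

By a theorem of Burago \cite{Bu}, there is a norm $\|\cdot\|$ on $\R^n$ such that $\dist(x,x')-\|x-x'\|$ is bounded.

For each $\xi\in\R^n$ there is a unique real $\Lambda(\xi)$ such that the equation $Lg_\xi+\Lambda(\xi)g_\xi=0$ has a positive solution with $g_\xi(x+z)=e^{\xi\cdot z}g_\xi(x)$ for $z\in\Z^n$. The set $K=\{\Lambda\le1\}$ is a compact convex neighborhood of $0$ with smooth boundary $\{\Lambda=1\}$. Put $\gamma(x)=\max_{\xi\in K}\xi\cdot x$. By the asymptotics of Murata and Tsuchida \cite{MT}, the kernel of $(L+1)^{-1}$ is at most $C|x-x'|^{(1-n)/2}e^{-\gamma(x-x')}$ for $|x-x'|\ge1$. Together these results give, for large $R$,
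\begin{equation}\label{per}
[v]_R^2\le C\int_{|\,\|x\|-R\,|\le C}|x|^{1-n}e^{2(\|x\|-\gamma(x))}\,dx.
\end{equation}

Let $B^*$ be the unit ball of the dual norm. For $\xi\in B^*$, the function $b(x)=\inf_{z\in\Z^n}(\dist(x,z)+\xi\cdot z)$ is finite, $|\nabla b|\le1$, and $b(x+z)=b(x)+\xi\cdot z$. So $y=e^{-b}g_\xi$ is periodic. Integrating $\dv_h(e^{-2b}g_\xi\nabla g_\xi)$ over the torus, we get
$$
\int_{\R^n/\Z^n}\bigl(|\nabla y|^2+(\Lambda(\xi)-|\nabla b|^2)y^2\bigr)\,dm=0.
$$
Hence $\Lambda(\xi)\le1$. Thus $B^*\subset K$ and $\|x\|\le\gamma(x)$. If $\xi$ lies in $\Xi=B^*\cap\partial K$, the same identity shows that $y$ is constant and $|\nabla b|=1$. Then $b$ is smooth, and the equation for $g_\xi=ye^b$ gives $Lb=0$.

Now let $\beta>0$. By \eqref{per} and dominated convergence, $\gamma(\vartheta)=\|\vartheta\|$ on a set of unit vectors $\vartheta$ of positive measure. Each such $\vartheta$ is the normal to $\partial K$ at a point of $\Xi$. The Gauss map of $\partial K$ is smooth, so $\Xi$ has positive surface measure, and the cone over $\Xi$ has positive Lebesgue measure.

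For $\xi\in\R^n$, let $b_\xi$ be the solution of $Lb_\xi=0$ with $b_\xi(x+z)=b_\xi(x)+\xi\cdot z$ and $b_\xi(0)=0$. It is unique and linear in $\xi$. For each $x$, the quadratic form $\xi\mapsto|\nabla b_\xi(x)|^2-|\nabla b_\xi(0)|^2$ vanishes on the cone over $\Xi$, hence identically. So the Gram matrix of $\nabla b_{e_1},\dots,\nabla b_{e_n}$ is constant. It is nondegenerate because $b_\xi$ is not constant for $\xi\ne0$. The functions $b_{e_i}$ are therefore local coordinates in which the metric has constant coefficients. In these coordinates the equations $Lb_{e_i}=0$ say that $\nabla h=0$.
\end{proof}

\section{Appendix}\label{sa}
\noindent{\bf Proof of Lemma \ref{l5}.} Let $\psi$ be a bounded function with $|\nabla\psi|\le1$, and let $\alpha>0$. If $X$ belongs to the domain of $G$ and $S(t)X=(p,V)$, then
$$
\Bigl|\frac d{dt}\int e^{2\alpha\psi}(p^2+|V|^2)\Bigr|=4\alpha\Bigl|\int e^{2\alpha\psi}pV\cdot\nabla\psi\Bigr|\le2\alpha\int e^{2\alpha\psi}(p^2+|V|^2).
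$$
So $\|e^{\alpha\psi}S(t)X\|\le e^{\alpha|t|}\|e^{\alpha\psi}X\|$, and by density this holds for all $X$. Take $\psi=\min(\dist(\cdot,\operatorname{supp}X),|t|+1)$ and let $\alpha\to\infty$. \qed

\medskip

\noindent{\bf Proof of Lemma \ref{l6}.} The map $z=(k-i)/(k+i)$ takes $\nu=w\,dk+\nu_s$ to a measure $\tilde\nu$ on the unit circle. This measure has no atom at $z=1$, and its density with respect to the normalized Lebesgue measure is $\pi(1+k^2)w$. The Szeg\H{o}--Kolmogorov--Krein formula (Chapter 2 of \cite{Si}) states that the infimum of $\int|P|^2d\tilde\nu$ over the functions $P$ of the disk algebra with $P(0)=1$ is the geometric mean of this density. That mean is $e^{\J(\nu)}$.

Multiplying $P$ by $1-((1+z)/2)^N$ and letting $N\to\infty$, we see that the extra condition $P(1)=0$ does not change the infimum. The functions $\widehat\kappa$ with complex $\kappa\in C_c^\infty(0,\infty)$ are uniformly dense in the ideal $\{P(1)=0\}$, because their closure contains $(k+i)^{-l}$ for all $l\ge1$. Finally, $\nu$ is even, so replacing $\kappa$ by its real part preserves the condition $\widehat\kappa(i)=1$ and does not increase $\int|\widehat\kappa|^2d\nu$. \qed

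\end{document}
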